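# The classification of polar actions on symmetric spaces of noncompact type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify polar actions on all Riemannian symmetric spaces of noncompact type, up to orbit equivalence. Every such action is the canonical extension, from a boundary component, of a product of trivial actions, Hermann actions, actions on rank one spaces, and seven exceptional actions related to $G_2$. We also determine the rank one actions, including those on $\mathbb HH^n$ and $\mathbb OH^2$. In particular we obtain all hyperpolar actions and all polar homogeneous foliations.

## 1. Introduction

Let $M=G/K$ be a symmetric space of noncompact type, possibly reducible, with $G=I(M)^0$. A closed connected subgroup $H\subset G$ acts *polarly* if some complete connected totally geodesic submanifold, called a *section*, meets every orbit, always orthogonally. The action is *hyperpolar* if the section is flat.

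**Previous results.** Polar actions on irreducible symmetric spaces of compact type are classified [Da, PoT, K1, KoL, GK]. In the noncompact type, complete classifications were known only for $\mathbb RH^n$ (Wu [Wu]) and $\mathbb CH^n$ (Díaz-Ramos, Domínguez-Vázquez and Kollross [DDK], after the case of foliations [BD]). See the introduction of [DL2] for a recent account. On other spaces the following special classes were understood:

- cohomogeneity one actions, by work of Berndt, Tamaru and others, completed by Sanmartín-López and Solonenko [SS];
- actions of reductive algebraic groups, by duality [K2, K4, KoL];
- polar actions without singular orbits, provided they are hyperpolar [BDT], or have codimension two in an irreducible space [DL1], or $M$ has rank one [DL2].

We solve the general problem, with no assumption on the rank, the cohomogeneity, the section or the orbit types.

**Canonical extensions.** Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition at $o\in M$, with involution $\theta$. Fix a maximal abelian subspace $\mathfrak a\subset\mathfrak p$, with root spaces $\mathfrak g_\alpha$ and simple roots $\Lambda$. For $\Phi\subset\Lambda$ let $\mathfrak m_\Phi\oplus\mathfrak n_\Phi$ be the standard parabolic subalgebra, with nilradical $\mathfrak n_\Phi$. Its Levi factor is a sum of ideals
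$$\mathfrak m_\Phi=\mathfrak c_\Phi\oplus\mathfrak a_\Phi\oplus\mathfrak g_\Phi .$$
Here $\mathfrak c_\Phi\subset\mathfrak k$, $\mathfrak a_\Phi=\bigcap_{\alpha\in\Phi}\ker\alpha$, and $\mathfrak g_\Phi$ is generated by the $\mathfrak g_{\pm\alpha}$, $\alpha\in\Phi$. The algebra $\mathfrak g_\Phi$ is the isometry algebra of the *boundary component* $B_\Phi=G_\Phi\cdot o$. Its simple ideals correspond to the components of $\Phi$ in the Dynkin diagram.

Write $\mathfrak g_\Phi=\mathfrak g^1\oplus\dots\oplus\mathfrak g^k$ as a sum of ideals, so that $B_\Phi=M^1\times\dots\times M^k$. Let $\mathfrak h^i\subset\mathfrak g^i$ be Lie algebras of closed subgroups and let $V\subset\mathfrak a_\Phi$ be any subspace. The closed connected group with Lie algebra
$$\mathfrak h^1\oplus\dots\oplus\mathfrak h^k\oplus V\oplus\mathfrak n_\Phi \tag{1}$$
is a *canonical extension* of the *blocks* $(\mathfrak g^i,\mathfrak h^i)$; compare [BDT, BT2, Do]. The cases $\Phi=\emptyset$ and $\Phi=\Lambda$ are allowed.

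We use the following blocks $(\mathfrak g,\mathfrak h)$, each up to automorphisms of $\mathfrak g$.

- **(T)** The trivial action, $\mathfrak h=0$.
- **(H)** Hermann actions: $\mathfrak h=\mathfrak g^\sigma$ for an automorphism $\sigma$ with $\sigma^2=1$. This includes $\mathfrak h=\mathfrak g$.
- **(E)** The five cohomogeneity one actions given by
$$\mathfrak g_{2(2)}\subset\mathfrak{so}(3,4),\quad \mathfrak g_2^{\mathbb C}\subset\mathfrak{so}(7,\mathbb C),\quad \mathfrak{sl}_3(\mathbb R)\subset\mathfrak g_{2(2)},\quad \mathfrak{su}(1,2)\subset\mathfrak g_{2(2)},\quad \mathfrak{sl}_3(\mathbb C)\subset\mathfrak g_2^{\mathbb C}.$$
- **(G)** The two cohomogeneity one actions with $\mathfrak g=\mathfrak g_{2(2)}$ or $\mathfrak g_2^{\mathbb C}$ and $\mathfrak h=\mathfrak m_\Psi\oplus[\mathfrak n_\Psi,\mathfrak n_\Psi]$, where $\Psi$ consists of the long simple root.
- **(R)** Polar actions of reductive algebraic subgroups on rank one spaces. These are dual to polar actions on compact rank one spaces and are listed in [K2, K4].
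- **(P)** On a rank one space with simple root $\alpha$,
$$\mathfrak h=\mathfrak k'\oplus\mathfrak b\oplus(\mathfrak g_\alpha\ominus\mathfrak v)\oplus\mathfrak g_{2\alpha}.$$
Here $\mathfrak b\in\{0,\mathfrak a\}$ and $\mathfrak v\subset\mathfrak g_\alpha$. Moreover $\mathfrak k'$ is the Lie algebra of a compact connected group $K'\subset Z_K(\mathfrak a)$ that preserves $\mathfrak v$ and acts polarly on it, with a section $S$ satisfying $[S,S]=0$. These data are made explicit in Section 7.

**Theorem 1.** *A closed connected subgroup of $G$ acts polarly on $M$ if and only if its action is orbit equivalent to a canonical extension (1) of blocks of types* (T), (H), (E), (G), (R), (P).

The constructions themselves are known: (E) comes from [BT1], (G) from [BT2], and (P) from [Wu, BB, DDK, K5]. What is new is that there is nothing else. The core of the proof is the following theorem, which uses no earlier classification of actions.

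**Theorem 2.** *Every polar action on $M$ is orbit equivalent to a canonical extension of polar blocks, each of which has a totally geodesic orbit or is of type* (G) *or* (P).

**Corollary 3.** *Up to orbit equivalence, the hyperpolar actions on $M$ are exactly the canonical extensions of Hermann actions and cohomogeneity one actions.*

**Corollary 4.** *A section of any polar action on $M$ is isometric to a product of a boundary component, real hyperbolic spaces and a Euclidean space.*

**Corollary 5.** *Up to congruence, the polar homogeneous foliations of $M$ (polar actions whose orbits all have the same dimension) are exactly those given by*
$$V\oplus\bigoplus_{\alpha\in I}\big(\mathfrak b_\alpha\oplus(\mathfrak g_\alpha\ominus\mathfrak v_\alpha)\oplus\mathfrak g_{2\alpha}\big)\oplus\mathfrak n_\Phi .$$
*Here $\Phi\subset\Lambda$, $I$ is a set of isolated vertices of the subdiagram $\Phi$, $V\subset\mathfrak a_\Phi$, $\mathfrak b_\alpha\subset\mathfrak a\ominus\ker\alpha$, and $\mathfrak v_\alpha\subset\mathfrak g_\alpha$ is abelian.*

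Different data can give equivalent actions. We do not determine all such coincidences.

## 2. Preliminaries

### 2.1. Polar actions

Let $B$ be the invariant symmetric form on $\mathfrak g$ that induces the metric on each $\mathfrak p_p=T_pM$. On each simple ideal it is a positive multiple of the Killing form. Put $\langle X,Y\rangle_p=-B(X,\theta_pY)$, omitting the subscript when $p=o$. The adjoint of $\operatorname{ad}X$ is $-\operatorname{ad}\theta X$. We write
$$\bar x=x-\theta x .$$

Let $\Sigma$ be totally geodesic, with tangent space $\mathfrak s$ at some point. The algebra $\mathfrak g_\Sigma=\mathfrak s+[\mathfrak s,\mathfrak s]$ is the span of all the tangent spaces of $\Sigma$, and it is $\theta_q$-stable for every $q\in\Sigma$. So the orthogonal projection $\pi_\Sigma:\mathfrak g\to\mathfrak g_\Sigma$ is the same for $B$ and for every $\langle\,,\rangle_q$ with $q\in\Sigma$. A Killing field $X$ is everywhere orthogonal to $\Sigma$ exactly when $\pi_\Sigma X=0$.

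Let $\nu\subset\mathfrak p$ be the normal space of $H\cdot o$, with the slice representation of $H_o^0$. We use three standard facts.

- **(F1)** [PaT] If $H$ is polar, it permutes the sections transitively. The slice representation is polar, and its sections are the tangent spaces of the sections through $o$. Hence each section $\mathfrak s$ of $\nu$ is a Lie triple system with $[\mathfrak s,\mathfrak s]\perp\mathfrak h$.
- **(F2)** [Da, Theorem 4] Let $\nu=\bigoplus\nu_j$ be an invariant orthogonal decomposition of a polar representation. Then each $\nu_j$ is polar, the orbits are products, and the sections are exactly the sums of sections of the $\nu_j$. In particular, arbitrary vectors $\xi_j\in\nu_j$ lie in a common section, and a fixed vector lies in every section.
- **(F3)** If a Lie triple system $\mathfrak s\subset\nu$ meets every orbit of the slice representation and $[\mathfrak s,\mathfrak s]\perp\mathfrak h$, then $\exp_o\mathfrak s$ is a section. This follows from the preceding paragraph, since every $H$-orbit meets $\exp_o\nu$; compare [BDT, DDK].

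For polar $H$, let $\hat H$ be the identity component of the closed group of elements of $G$ that preserve every $H$-orbit. A Killing field is tangent to the principal orbits exactly when it is orthogonal to all sections. Hence, for any section $\Sigma$,
$$\hat{\mathfrak h}=\bigcap_{h\in H}\operatorname{Ad}(h)\mathfrak g_\Sigma^\perp\ \text{ is the largest $\operatorname{ad}\mathfrak h$-invariant subspace of }\mathfrak g_\Sigma^\perp. \tag{2}$$
We call $H$ *saturated* if $H=\hat H$. Facts (F1)–(F3) and (2) also hold in the compact type.

For $X\in\mathfrak h$ and $t\in T_o(H\cdot o)$, the second fundamental form of $H\cdot o$ is given by
$$II(X_{\mathfrak p},t)=\text{the $\nu$-component of }[X_{\mathfrak k},t]. \tag{3}$$

### 2.2. Gradings

See [Kn] for the structure theory used here. Let $H_\gamma\in\mathfrak a$ be dual to the root $\gamma$. For $0\ne x\in\mathfrak g_\gamma$ we have $[\theta x,x]=|x|^2H_\gamma$, and the representation theory of $\mathfrak{sl}_2$ gives
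$$(\operatorname{ad}x)^k:\mathfrak g_\beta\to\mathfrak g_{\beta+k\gamma}\ \text{ is onto if }\ \frac{2\langle\beta,\gamma\rangle}{|\gamma|^2}\ge-k,\ \text{ and bijective if equality holds.} \tag{4}$$
The simple root spaces generate the sum of the positive root spaces. For arbitrary $x,y\in\mathfrak g$,
$$[\theta x,y]=0\ \Longrightarrow\ |[x,y]|^2=-\langle[[\theta x,x],y],y\rangle. \tag{5}$$

Let $\mathfrak f$ be a noncompact simple Lie algebra and $\alpha$ a simple restricted root. Grade $\mathfrak f=\bigoplus\mathfrak f_k$ by the coefficient of $\alpha$, with grading element $Z$. Put
$$\mathfrak f_+=\bigoplus_{k>0}\mathfrak f_k,\qquad E=\mathfrak f_0\cap\mathfrak p,\qquad\mathfrak d=E+[E,E].$$
Then $\mathfrak f_{k+1}=[\mathfrak f_1,\mathfrak f_k]$ for $k\ge1$. The algebra $\mathfrak d$ contains all root spaces of degree $0$. It is the sum of $\mathbb RZ$ and one simple ideal for each component of the diagram with $\alpha$ removed. Rank always means real rank.

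**Lemma 2.1.** *Let $S\ne0$ be an $E$-invariant subspace of $\mathfrak f_1$.*

*(a) We have $S\cap\mathfrak g_\alpha\neq0$. The algebra $\mathfrak d$ acts faithfully on $S$, and $E+\mathfrak f_1+\theta S$ generates $\mathfrak f$.*

*(b) If $\operatorname{rank}\mathfrak f\ge2$, then $[S,S]=\mathfrak f_2$. If in addition $S\ne\mathfrak f_1$, then $\mathfrak f_2\ne0$, $\mathfrak f_3=0$ and $[S,\mathfrak f_1\ominus S]=0$.*

*(c) The $\mathfrak f_0$-module $\mathfrak f_2$ is zero or irreducible.*

*Proof.* Both $S$ and $S'=\mathfrak f_1\ominus S$ are $\mathfrak d$-invariant. Hence they are sums of their intersections with root spaces.

(a) The space $\mathfrak g_\alpha$ generates the $\mathfrak d$-module $\mathfrak f_1$, so it is not contained in $S'$. Choose $0\ne x\in S\cap\mathfrak g_\alpha$. Each simple ideal of $\mathfrak d$ contains $H_\beta$ for a neighbour $\beta$ of $\alpha$. Both $H_\beta$ and $Z$ act nontrivially on $x$, which gives faithfulness. By (4), $(\operatorname{ad}\theta x)^2\mathfrak g_\alpha=\mathfrak g_{-\alpha}$. So the generated algebra contains $\mathfrak g_{\pm\beta}$ for every simple $\beta$.

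(b) We may assume $S'\ne0$. Suppose $\alpha$ has a neighbour $\beta$ with $|\beta|\le|\alpha|$. Then (a) and (4) put $\mathfrak g_{\alpha+\beta}$ inside both $S$ and $S'$, which is absurd. So $\alpha$ is shorter than all its neighbours. Type $G_2$ is excluded, because there $\mathfrak f_1$ is the standard module of $\mathfrak{sl}_2(\mathbb R)$ or $\mathfrak{sl}_2(\mathbb C)$, which is irreducible over $\mathbb R$. Thus the type is $B_r$ or $BC_r$, with
$$\alpha=e_r,\qquad\mathfrak f_1=\bigoplus_i\mathfrak g_{e_i},\qquad\mathfrak f_2=\bigoplus_{i\le j}\mathfrak g_{e_i+e_j},\qquad\mathfrak f_3=0 .$$
Put $S_i=S\cap\mathfrak g_{e_i}$ and $S'_i=S'\cap\mathfrak g_{e_i}$. Let $i\neq j$ and $0\ne T\in\mathfrak g_{e_i-e_j}$. By (4), $\operatorname{ad}T$ maps $S_j$ bijectively to $S_i$, and $S'_j$ bijectively to $S_i'$. In particular $S_i\neq0$. For $0\ne x\in S_i$, (4) gives
$$\mathfrak g_{e_i+e_j}=[x,[x,\mathfrak g_{e_j-e_i}]]\subset[S,S],\qquad \mathfrak g_{2e_i}=[T,\mathfrak g_{e_i+e_j}]\subset[S,S].$$

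Now let $y\in S'_j$. The vector $[\theta x,y]\in\mathfrak g_{e_j-e_i}\subset\mathfrak d$ is orthogonal to $\mathfrak d$, because $[\mathfrak d,x]\subset S$. So it vanishes, and $[x,y]=0$ by (5). Since $[x,T]=0$, also $[x,[T,y]]=0$. Hence $[S,S']=0$.

(c) This is classical; we recall the argument. Suppose $\mathfrak f_2=V_1\oplus V_2$ with nonzero orthogonal submodules. Then $[\theta V_1,V_2]$ is contained in $\mathfrak f_0$ and orthogonal to it, so it is zero. For an orthonormal basis $x_i$ of $V_1$, the element $C=\sum[\theta x_i,x_i]\in E$ satisfies $\langle C,T\rangle=\operatorname{tr}(\operatorname{ad}T|_{V_1})$ for $T\in\mathfrak f_0$. So $C$ is a positive multiple of $Z$. Summing (5) over the $x_i$, with $0\ne y\in V_2$, gives a contradiction. ∎

## 3. A normal position for polar groups

Every $X\in\mathfrak g$ has a real Jordan decomposition $X=X_e+X_h+X_n$ into commuting elliptic, hyperbolic and nilpotent parts. Their adjoint operators are polynomials in $\operatorname{ad}X$ without constant term.

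**Lemma 3.1.** *If $H$ is polar and saturated and $X\in\mathfrak h$, then $X_e,X_h,X_n\in\mathfrak h$.*

*Proof.* The three parts normalize $\mathfrak h$. If $Y$ normalizes $\mathfrak h$ and $h\in H$, then $\operatorname{Ad}(h^{-1})Y-Y\in\mathfrak h$. Hence
$$\pi_{h\Sigma}Y=\operatorname{Ad}(h)\pi_\Sigma Y. \tag{6}$$
It follows that the number
$$c=B(\pi_\Sigma X_h,\pi_\Sigma X_h)-B(\pi_\Sigma X_e,\pi_\Sigma X_e)$$
does not depend on the section $\Sigma$.

Choose $p\in M$ with $X_e\in\mathfrak k_p$ and $X_h\in\mathfrak p_p$. The common centralizer of $X_e$ and $X_h$ is reductive and contains $X_n$. By the Jacobson–Morozov theorem it contains an element $A$ with $[A,X_n]=X_n$. At $p_t=\exp(tA)p$ we still have $X_e\in\mathfrak k_{p_t}$ and $X_h\in\mathfrak p_{p_t}$, whereas $|X_n|_{p_t}=e^{-t}|X_n|_p$.

Let $\Sigma_t$ be a section through $p_t$. The projection $\pi_{\Sigma_t}$ commutes with $\theta_{p_t}$ and kills $X$. Therefore
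$$c=|\pi_{\Sigma_t}X_h|_{p_t}^2+|\pi_{\Sigma_t}X_e|_{p_t}^2=|\pi_{\Sigma_t}X_n|_{p_t}^2\le e^{-2t}|X_n|_p^2 .$$
So $c=0$ and all three projections vanish. Now apply (6) and (2). ∎

**Proposition 3.2.** *Let $H$ be polar and saturated. After conjugation there is $\Psi\subset\Lambda$ such that*
$$\mathfrak h=\mathfrak l\ltimes\mathfrak u,\qquad\theta\mathfrak l=\mathfrak l\subset\mathfrak m_\Psi,\qquad\mathfrak u\subset\mathfrak n_\Psi. \tag{7}$$

*Proof.* By Lemma 3.1, $\mathfrak h$ contains the semisimple and nilpotent parts of its elements. Such a linear Lie algebra is a semidirect product $\mathfrak l\ltimes\mathfrak u$, where $\mathfrak l$ acts completely reducibly and the ideal $\mathfrak u$ consists of nilpotent elements [Bo, VII, §5].

Let $X$ lie in the centre $\mathfrak z$ of $\mathfrak l$. Then $X$ is semisimple, and $X_e\in\mathfrak h$ centralizes $\mathfrak l$. So $X_e=A+U$ with $A\in\mathfrak z$, $U\in\mathfrak u$ and $[A,U]=0$. Uniqueness of the Jordan decomposition gives $U=0$. Thus $\mathfrak z$ is spanned by elliptic and hyperbolic elements.

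By the Karpelevich–Mostow theorem, some Cartan involution preserves $[\mathfrak l,\mathfrak l]$, and hence its centralizer $\mathfrak c$. The algebra $\mathfrak z$ lies in a Cartan subalgebra of $\mathfrak c$. Conjugating the involution by the connected group of $\mathfrak c$, we may assume that it also preserves this Cartan subalgebra. The elliptic elements of $\mathfrak z$ then lie in $\mathfrak k$ and the hyperbolic ones in $\mathfrak p$. So we may assume $\theta\mathfrak l=\mathfrak l$.

By the Borel–Tits theorem [BoT], there is a parabolic subalgebra $\mathfrak q$ that contains the normalizer of $\mathfrak u$ and whose nilradical contains $\mathfrak u$. Then $\mathfrak l\subset\mathfrak q\cap\theta\mathfrak q$. Conjugation by an element of $K$ makes $\mathfrak q$ standard. ∎

## 4. Splitting into blocks

Let $H$ be polar and as in (7). Write
$$\mathfrak n=\mathfrak n_\Psi,\qquad \mathfrak v=\mathfrak n\ominus\mathfrak u,\qquad\mathfrak e=\mathfrak m_\Psi\cap\mathfrak p,\qquad\nu_0=\mathfrak e\ominus(\mathfrak l\cap\mathfrak p).$$
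The $\theta$-stable algebra $\mathfrak l$ preserves $\mathfrak u$, and therefore $\mathfrak v$. The isotropy algebra at $o$ is $\mathfrak l\cap\mathfrak k$, and $\nu=\nu_0\oplus\bar{\mathfrak v}$ is an invariant decomposition. We identify the representations $\mathfrak v$ and $\bar{\mathfrak v}$. Let $\mathfrak n[\lambda]$ denote the weight spaces of $\mathfrak a_\Psi$ in $\mathfrak n$, and put $\mathfrak v[\lambda]=\mathfrak v\cap\mathfrak n[\lambda]$.

**Lemma 4.1.**

*(a) The spaces $\mathfrak u$ and $\mathfrak v$ are $\mathfrak e$-invariant. In particular they are $\mathfrak a$-invariant.*

*(b) If $\lambda\ne\mu$, then $[\mathfrak v[\lambda],\mathfrak v[\mu]]\subset\mathfrak v$. If $S$ is a section of $\mathfrak v[\lambda]$, then $[S,S]\subset\mathfrak v$.*

*(c) The algebra $\mathfrak u$ is an ideal of $\mathfrak n$.*

*Proof.* Let $\xi\in\nu_0$ and $x\in\mathfrak v$. By (F2), $\xi$ and $\bar x$ lie in a common section. So $[\xi,\bar x]=(1+\theta)[\xi,x]$ is orthogonal to $\mathfrak u$, that is, $[\xi,x]\in\mathfrak v$. As $\mathfrak e=\nu_0\oplus(\mathfrak l\cap\mathfrak p)$ acts by symmetric operators, this proves (a).

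For $x\in\mathfrak v[\lambda]$ and $y\in\mathfrak v[\mu]$, the four terms of
$$[\bar x,\bar y]=[x,y]-[x,\theta y]-[\theta x,y]+[\theta x,\theta y]$$
have weights $\pm\lambda\pm\mu$. In both situations of (b), $\bar x$ and $\bar y$ lie in a common section, so this sum is orthogonal to $\mathfrak u$. By (a), so is each of its weight components. This proves (b).

It also shows that $[\theta x,y]\perp\mathfrak u$ when $\lambda\ne\mu$. When $\lambda=\mu$ this holds trivially, since the weight is zero. Therefore $\langle[x,u],y\rangle=-\langle u,[\theta x,y]\rangle=0$ for all $x,y\in\mathfrak v$ and $u\in\mathfrak u$. This proves (c). ∎

**From now on $H$ is saturated and $\Psi$ is maximal subject to (7).**

For $\alpha\in\Lambda\setminus\Psi$, let $\Gamma_\alpha$ be the component of $\Psi\cup\{\alpha\}$ containing $\alpha$. Let $\mathfrak f^\alpha=\mathfrak g_{\Gamma_\alpha}$, graded by $\alpha$ as in §2.2, and let $E^\alpha=\mathfrak f_0^\alpha\cap\mathfrak p\subset\mathfrak e$. Then
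$$\mathfrak f^\alpha_k=\mathfrak n[k\alpha]\quad(k\ge1),\qquad\mathfrak n=\mathfrak f^\alpha_+\oplus\mathfrak n_{\Psi\cup\{\alpha\}} .$$
Since $\mathfrak u$ is $\mathfrak a$-invariant, maximality of $\Psi$ gives
$$\mathfrak u\cap\mathfrak f^\alpha_+\ne0. \tag{8}$$
Put
$$I=\{\alpha\in\Lambda\setminus\Psi:\mathfrak v\cap\mathfrak f_1^\alpha\ne0\},\qquad\Phi=\Psi\cup I .$$

**Lemma 4.2.** *We have $\mathfrak v\subset\bigoplus_{\alpha\in I}\mathfrak f_+^\alpha$; in particular $\mathfrak n_\Phi\subset\mathfrak h$. The $\mathfrak f^\alpha$, $\alpha\in I$, are distinct simple ideals of $\mathfrak g_\Phi$.*

*Proof.* Fix $\alpha\in I$. The algebra $\mathfrak f^\alpha$ acts on $\mathfrak n_{\Psi\cup\{\alpha\}}=\mathfrak u'\oplus\mathfrak v'$, where $\mathfrak u'\subset\mathfrak u$ and $\mathfrak v'\subset\mathfrak v$. By Lemma 4.1(a),(c), the space $\mathfrak u'$ is invariant under $E^\alpha$ and $\mathfrak f_1^\alpha$. By Lemma 4.1(b), $\mathfrak v\cap\mathfrak f_1^\alpha$ preserves $\mathfrak v'$. Taking adjoints, $\theta(\mathfrak v\cap\mathfrak f_1^\alpha)$ preserves $\mathfrak u'$.

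By Lemma 2.1(a), all of $\mathfrak f^\alpha$ preserves $\mathfrak u'$, and hence also $\mathfrak v'$. Since $\mathfrak u$ is an ideal of $\mathfrak n$,
$$[\mathfrak u\cap\mathfrak f_+^\alpha,\mathfrak v']\subset\mathfrak u\cap\mathfrak v'=0 .$$
By (8) and the simplicity of $\mathfrak f^\alpha$, we conclude that
$$[\mathfrak f^\alpha,\mathfrak v']=0. \tag{9}$$

It follows that $[\mathfrak f_1^\alpha,\mathfrak n_{\Psi\cup\{\alpha\}}]\subset\mathfrak u$. This inclusion also holds for $\alpha\in\Lambda\setminus\Phi$, because then $\mathfrak f_1^\alpha$, and hence $\mathfrak f^\alpha_+$, lies in the ideal $\mathfrak u$. The spaces $\mathfrak f_1^\alpha$, $\alpha\notin\Psi$, generate $\mathfrak n$. So if the weight $\mu$ is not a multiple of the restriction of a simple root, then
$$\mathfrak n[\mu]=\sum_{\alpha\notin\Psi}[\mathfrak f_1^\alpha,\mathfrak n[\mu-\alpha]]\subset\sum_{\alpha\notin\Psi}[\mathfrak f_1^\alpha,\mathfrak n_{\Psi\cup\{\alpha\}}]\subset\mathfrak u .$$
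This proves the first claim.

Let $\alpha\ne\beta$ in $I$. By (9), $\mathfrak f^\alpha$ centralizes $\mathfrak v\cap\mathfrak g_\beta$, which is nonzero by Lemma 2.1(a). So $\beta$ is orthogonal to $\Gamma_\alpha$. Thus $\Gamma_\alpha$ is a component of $\Phi$ containing no other element of $I$. ∎

When $\alpha\in I$ is fixed we drop the superscript, and write $\mathfrak u_k=\mathfrak u\cap\mathfrak f_k$ and $\mathfrak v_k=\mathfrak v\cap\mathfrak f_k$. We note that
$$\operatorname{rank}\mathfrak f\ge2\ \Longrightarrow\ \mathfrak u_2\ne0. \tag{10}$$
Indeed, if $\mathfrak u_1\ne0$, then $\mathfrak u_2\supset[\mathfrak u_1,\mathfrak u_1]=\mathfrak f_2\ne0$ by Lemma 2.1(b). If $\mathfrak u_1=\mathfrak u_2=0$, then Lemma 4.1(b) gives inductively $\mathfrak f_{k+1}=[\mathfrak v_1,\mathfrak v_k]\subset\mathfrak v$ for $k\ge2$, contradicting (8).

**Lemma 4.3.** *Let $\alpha\in I$. Either $E\subset\mathfrak l$, or $\mathfrak f$ has rank one and $E\subset\nu_0$.*

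*Proof.* For $\xi\in\mathfrak e$ let $\rho(\xi)=\operatorname{ad}\xi|_{\mathfrak v_1}$, a symmetric operator. Lemmas 4.2 and 2.1(a) give $\ker\rho=\mathfrak e\ominus E$.

Fix a section $\mathfrak s_0$ of $\nu_0$. Let $\xi\in\mathfrak s_0$, $\eta\in\mathfrak e\ominus\mathfrak s_0$ and $x\in\mathfrak v_1$. By (F2), some section of $\nu$ contains $\xi$ and $\bar x$ and is orthogonal to $\eta$. It is a Lie triple system, so
$$0=\langle[\bar x,[\bar x,\xi]],\eta\rangle=2\langle\rho(\xi)x,\rho(\eta)x\rangle .$$
As $x$ is arbitrary, $\rho(\xi)$ and $\rho(\eta)$ anticommute.

Let $Z'$ be the $\mathfrak s_0$-component of the grading element $Z$, and put $\Pi=\rho(Z')$. Since $\rho(Z)=1$, the operators $\Pi$ and $1-\Pi$ anticommute. So $\Pi$ is a projection. If an operator anticommutes with a projection, both of its products with that projection vanish. Hence
$$\rho(\eta)\Pi=\Pi\rho(\eta)=0,\qquad\rho(\xi)(1-\Pi)=(1-\Pi)\rho(\xi)=0 .$$
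In particular $\Pi$ commutes with $\rho(\mathfrak e)$. By faithfulness, the $E$-component of $Z'$ is central in $\mathfrak d$, hence a multiple of $Z$. So $\Pi=0$ or $\Pi=1$.

If $\Pi=0$, then $\rho(\mathfrak s_0)=0$, so $\mathfrak s_0\perp E$. Since $E$ is invariant under $H_o^0$, we get $\nu_0\perp E$. That is, $E\subset\mathfrak l$.

If $\Pi=1$, then $\rho(\mathfrak e\ominus\mathfrak s_0)=0$, so $E\subset\mathfrak s_0$. Let $S$ be a section of $\mathfrak v_1$. For $\xi\in E$ and $x\in S$, the Lie triple property gives $\overline{[\xi,x]}=[Z,[\xi,\bar x]]\in\bar S$. So $S$ is $E$-invariant. If the rank were at least two, Lemmas 2.1(b) and 4.1(b) would give $\mathfrak f_2=[S,S]\subset\mathfrak v$, contradicting (10). ∎

Let $\mathfrak g^0$ be the sum of the remaining simple ideals of $\mathfrak g_\Phi$. Then $\mathfrak g^0\subset\mathfrak m_\Psi$ and
$$\mathfrak m_\Phi=\mathfrak c_\Phi\oplus\mathfrak a_\Phi\oplus\mathfrak g^0\oplus\bigoplus_{\alpha\in I}\mathfrak f^\alpha. \tag{11}$$

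**Proposition 4.4.** *The group $H$ has the same orbits as the canonical extension of the blocks $\mathfrak h\cap\mathfrak g^0$ and $\mathfrak h\cap\mathfrak f^\alpha$ $(\alpha\in I)$, with $V=\mathfrak h\cap\mathfrak a_\Phi$. These blocks are polar, and the first has a totally geodesic orbit.*

*Proof.* Let $Y\in\mathfrak a_\Phi$, and let $Y'$ be its $\nu_0$-component. Since $Y$ centralizes the $\theta$-stable algebra $\mathfrak l$, so does $Y'$. Hence $Y'$ is tangent to every section $\Sigma$ through $o$. As $Y-Y'\in\mathfrak h$, we have $Y'=\pi_\Sigma Y$.

By Lemma 4.2, $\mathfrak g_\Sigma\subset\mathfrak m_\Phi$, so $Y$ centralizes $\mathfrak g_\Sigma$. Since $\pi_\Sigma$ is $\mathfrak g_\Sigma$-equivariant, $Y'$ does too. Thus $Y'$ centralizes $\mathfrak l+\nu$. This space contains $\mathfrak e$ and meets $\overline{\mathfrak g_\alpha}$ nontrivially for each $\alpha\in I$. Therefore $Y'\in\mathfrak a_\Phi$.

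Together with Lemmas 4.2 and 4.3, this shows that $\nu$ is the sum of its intersections with the ideals in (11). By (F2), the same holds for each section of $\nu$, and hence for $\mathfrak g_\Sigma$.

Consider the sum of $\mathfrak n_\Phi$ and the projections of $\mathfrak h\cap\mathfrak m_\Phi$ to these ideals. It is a subalgebra that contains $\mathfrak h$ and is orthogonal to $\mathfrak g_\Sigma$. By (2) it equals $\mathfrak h$.

The summand in $\mathfrak c_\Phi$ can be dropped without changing the orbits, because its group fixes $G_\Phi A_\Phi\cdot o$ pointwise and this submanifold meets every $N_\Phi$-orbit. The blocks are polar by (F3). Finally, $\mathfrak h\cap\mathfrak g^0=\mathfrak l\cap\mathfrak g^0$ is $\theta$-stable, so its orbit through $o$ is totally geodesic. ∎

## 5. Proof of Theorem 2

By Propositions 3.2 and 4.4, it remains to identify the block $\mathfrak h\cap\mathfrak f^\alpha$ for a fixed $\alpha\in I$. In this section $\mathfrak h,\mathfrak l,\mathfrak u,\mathfrak v,\nu$ denote the intersections of these spaces with $\mathfrak f=\mathfrak f^\alpha$. So $\mathfrak u\ne0$ and $\mathfrak v_1\ne0$. We first observe:
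$$\text{if $E\subset\mathfrak l$ and $[\mathfrak u,\mathfrak v]=0$, then the orbit through $o$ is totally geodesic.} \tag{12}$$
Indeed, in this case $\nu=\bar{\mathfrak v}$ and $[\mathfrak h,\mathfrak v]\subset\mathfrak v$. For $X\in\mathfrak h$ and $y\in\mathfrak v$ we get
$$\langle[X_{\mathfrak k},X_{\mathfrak p}],\bar y\rangle=\langle[\theta X,X],y\rangle=\langle X,[y,X]\rangle=0 .$$
So (12) follows from (3).

### Rank at least two

Here $E\subset\mathfrak l$ by Lemma 4.3, and $\mathfrak u_2\ne0$ by (10).

If $\mathfrak u_1\ne0$, then Lemma 2.1(b) gives $\mathfrak f_3=0$ and $[\mathfrak u_1,\mathfrak v_1]=0$, so (12) applies. If $\mathfrak u_1=0$ and $\mathfrak f_3=0$, then (12) applies again. So assume $\mathfrak v_1=\mathfrak f_1$ and $\mathfrak f_3\ne0$. The restricted root system is then exceptional.

The function $\frac14|[\theta x,x]|^2$ on $\mathfrak f_1$ is invariant under $\mathfrak f_0\cap\mathfrak k$. Its gradient is
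$$x^\#=[[\theta x,x],x].$$
For regular $x$, both $x$ and $x^\#$ lie in the section through $x$. By Lemma 4.1(b) and continuity, $[x,x^\#]\in\mathfrak v_2$ for all $x\in\mathfrak f_1$.

The span of these brackets is invariant under $\mathfrak f_0\cap\mathfrak k$. So the $\mathfrak d$-module it generates is $\mathfrak f_0$-invariant, and it lies in $\mathfrak v_2\ne\mathfrak f_2$. By Lemma 2.1(c),
$$[x,x^\#]=0\quad\text{for all }x\in\mathfrak f_1. \tag{13}$$

Suppose the type is not $G_2$. Then the ratio of any two squared root lengths is at most $2$. A root of degree three is a sum of three roots of degree one, so two of these, say $\beta$ and $\gamma$, satisfy $\langle\beta,\gamma\rangle<0$. Then $\beta-\gamma$ is too long to be a root.

For unit vectors $x_\beta\in\mathfrak g_\beta$ and $x_\gamma\in\mathfrak g_\gamma$, (5) gives $[x_\beta,x_\gamma]\ne0$. For $x=sx_\beta+x_\gamma$ we have $[\theta x,x]=s^2H_\beta+H_\gamma$, and hence
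$$[x,x^\#]=s\,(\gamma-\beta)(s^2H_\beta+H_\gamma)\,[x_\beta,x_\gamma].$$
Since $(\gamma-\beta)(H_\gamma)>0$, this is nonzero for small $s\ne0$. That contradicts (13).

So $\mathfrak f$ is $\mathfrak g_{2(2)}$ or $\mathfrak g_2^{\mathbb C}$, and $\alpha$ is short. Here $\mathfrak f_4=0$, and $[\mathfrak f_1,z]=\mathfrak f_3$ for every nonzero $z\in\mathfrak f_2$. Since $\mathfrak u_2\ne0$, Lemma 4.1(c) gives $\mathfrak f_3\subset\mathfrak u$. Lemma 4.1(b) then forces $\mathfrak v_2=0$. Thus
$$\mathfrak d\oplus\mathfrak f_2\oplus\mathfrak f_3\subset\mathfrak h\subset\mathfrak f_0\oplus\mathfrak f_2\oplus\mathfrak f_3 .$$
The group of $\mathfrak d\cap\mathfrak k$ is transitive on the unit sphere of $\mathfrak f_1=\mathbb R^2$ or $\mathbb C^2$. So all three algebras act with cohomogeneity one and have the same orbits. This is type (G).

### Rank one

If $\mathfrak v_2=0$, the sections of $\mathfrak v_1$ are abelian by Lemma 4.1(b), and the block is of type (P).

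Suppose $\mathfrak v_2\ne0$. By (4), $[x,\mathfrak f_1]=\mathfrak f_2$ for every nonzero $x\in\mathfrak f_1$. Since $\mathfrak u$ is an ideal of $\mathfrak f_+$, it follows that $\mathfrak u_1=0$. If $E\subset\mathfrak l$, then (12) applies. We show that the other case, $E=\mathbb RZ\subset\nu$, cannot occur.

In that case $\mathfrak l\subset\mathfrak k$. Let $S$ be any section of $\mathfrak f_1$ and $S_2$ any section of $\mathfrak v_2$. Let $\Sigma$ be the section tangent to $\mathbb RZ\oplus\bar S\oplus\bar S_2$. The algebra $\mathfrak g_\Sigma$ contains $Z$, so it is graded, and its parts of degree $1$ and $2$ are $S$ and $S_2$. Hence
$$[\theta S,S_2]\subset S,\qquad[S,S]\subset S_2\qquad\text{for all such }S,S_2 .$$

For $0\ne z\in\mathfrak v_2$, define the skew-symmetric operator $J_zx=-[\theta x,z]$ on $\mathfrak f_1$. Since $z$ lies in some $S_2$, this operator preserves every $S$. Moreover
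$$[x,J_zx]=[[\theta x,x],z]=2|\alpha|^2|x|^2z .$$
So $J_z$ is invertible and $z$ lies in every $S_2$. Thus $S_2=\mathfrak v_2$, which means that $\mathfrak l$ acts trivially on $\mathfrak v_2$. In particular $\mathfrak l$ commutes with $J_z$.

Let $T\in\mathfrak l$. For every $x\in\mathfrak f_1$ we have $\langle[T,x],J_zx\rangle=0$, because $x$ and $J_zx$ lie in a common section. So the symmetric operator $J_z\circ\operatorname{ad}T$ vanishes, and $\mathfrak l$ acts trivially on $\mathfrak f_1$. Then $S=\mathfrak f_1$ and $\mathfrak f_2=[S,S]\subset\mathfrak v$. This gives $\mathfrak u=0$, a contradiction.

Theorem 2 is proved. ∎

## 6. Proof of Theorem 1

We treat blocks with a totally geodesic orbit by duality, following Kollross [K2]. First we show that duality applies to them.

**Lemma 6.1.** *Let $H$ be polar and saturated, with $H\cdot o$ totally geodesic. Then $\theta\mathfrak h=\mathfrak h$. The algebra $\mathfrak h^*=(\mathfrak h\cap\mathfrak k)\oplus i(\mathfrak h\cap\mathfrak p)$ belongs to a compact, saturated group acting polarly on the simply connected compact dual $M^*$.*

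*Proof.* Let $\mathfrak t=T_o(H\cdot o)$. Let $\mathfrak k_1$ be the Lie algebra of all $T\in\mathfrak k$ that preserve $\nu$ and are tangent to the orbits of the slice representation. Given the first condition, the second is equivalent to $T\perp[\mathfrak s,\mathfrak s]$ for all sections $\mathfrak s$ of $\nu$. By (3) and (F1), $X_{\mathfrak k}\in\mathfrak k_1$ for all $X\in\mathfrak h$. So for $X,Y\in\mathfrak h$,
$$[X_{\mathfrak p},Y_{\mathfrak p}]=[X,Y]_{\mathfrak k}-[X_{\mathfrak k},Y_{\mathfrak k}]\in\mathfrak k_1 .$$
Thus $\mathfrak g_{H\cdot o}=\mathfrak t+[\mathfrak t,\mathfrak t]$ is orthogonal to $\mathfrak g_\Sigma$ for a section $\Sigma$ through $o$. It is $\operatorname{Ad}(H)$-invariant, so it lies in $\mathfrak h$ by (2). Hence $\mathfrak h=(\mathfrak h\cap\mathfrak k)\oplus\mathfrak t$.

Now $\mathfrak h$ is reductive, with centre $\mathfrak z_{\mathfrak k}\oplus\mathfrak z_{\mathfrak p}$. Here $\mathfrak z_{\mathfrak k}$ is the Lie algebra of the compact group $Z(H)\cap K$. We may assume $\mathfrak z_{\mathfrak p}\subset\mathfrak a$. Let $\mathfrak z'\supset\mathfrak z_{\mathfrak p}$ be the intersection of the kernels of the roots that vanish on $\mathfrak z_{\mathfrak p}$. The group $\exp(i\mathfrak z')$ is a compact torus. So compactness of the dual group follows once we show $\mathfrak z'=\mathfrak z_{\mathfrak p}$.

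Suppose $0\ne Y'\in\mathfrak z'\ominus\mathfrak z_{\mathfrak p}$. The spaces $\mathfrak z'$ and $\mathfrak z_{\mathfrak p}$ have the same centralizer, so $Y'$ centralizes $\mathfrak h$. Its projection to $\mathfrak h$ therefore lies in $\mathfrak z_{\mathfrak p}$, and so vanishes. Hence $Y'$ is a fixed normal vector and lies in every section of $\nu$.

Choose a root $\beta$ with $\beta(Y')\ne0$. By the definition of $\mathfrak z'$ there is $Y\in\mathfrak z_{\mathfrak p}$ with $\beta(Y)\ne0$. For $0\ne x\in\mathfrak g_\beta$, the vector $\bar x$ is orthogonal to the centralizer of $Y$, so it is normal. The Lie triple property gives
$$0=\langle[\bar x,[\bar x,Y']],Y\rangle=2\beta(Y)\beta(Y')|x|^2,$$
a contradiction.

The dual action has the same slice representation, so it is polar by (F3). It is saturated because (2) depends only on the complexifications of $\mathfrak h$ and $\mathfrak g_\Sigma$. ∎

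We use the following published results.

- **(C1)** [KrL, Theorem 5.5], [K3, Theorems A, B]. A polar action of a compact connected group on a simply connected symmetric space of compact type is orbit equivalent to a product of actions. Each factor is trivial, or Hermann (possibly transitive), or of cohomogeneity one, or an action on a rank one space.
- **(C2)** [BT1]. Consider a cohomogeneity one action with a totally geodesic singular orbit on an irreducible symmetric space of noncompact type. Either that orbit is reflective, that is, the fixed set of an involutive isometry, or the action is orbit equivalent to one of type (E).

**Necessity.** By Theorem 2, it suffices to split an action as in Lemma 6.1 into blocks of the listed types. Since $\mathfrak h^*$ is saturated, it splits according to (C1), and so does $\mathfrak h$. We treat one factor at a time. Trivial factors give (T), and rank one factors give (R).

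For a Hermann factor, $\mathfrak h^*$ contains the fixed algebra of an involution $\sigma$ of $\mathfrak g^*$. The nonzero $(-1)$-eigenspaces in the minimal $\sigma$-invariant ideals are irreducible and pairwise inequivalent modules for this fixed algebra. So $\mathfrak h^*$ is the sum of the fixed algebra and some of these ideals, and is itself the fixed algebra of an involution. Equivalently, its Killing-orthogonal complement brackets into $\mathfrak h^*$. This property depends only on the complexification, so $\mathfrak h$ is of type (H).

For a cohomogeneity one factor, the slice representation is irreducible. A proper $\theta$-stable subalgebra containing $\mathfrak h$ cannot contain $\mathfrak p$, so it has the same $\mathfrak p$-part as $\mathfrak h$. By (2) it equals $\mathfrak h$. Thus $\mathfrak h$ is a maximal $\theta$-stable subalgebra. There are two cases.

- Suppose $\mathfrak h$ projects onto every simple ideal. By Goursat's lemma, its projection to some pair of simple ideals is the graph of an isomorphism. By maximality, $\mathfrak h$ is the sum of this graph and the other ideals. This is type (H).
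- Otherwise maximality shows that $\mathfrak h$ contains all simple ideals but one. So we may assume that $\mathfrak g$ is simple and, in view of (R), of rank at least two. There is then no totally geodesic hypersurface, so (C2) applies. If the orbit is reflective, the reflection induces an involution $\sigma\neq1$ that commutes with $\theta$ and fixes $\mathfrak h$. By maximality $\mathfrak h=\mathfrak g^\sigma$. So the type is (H) or (E).

**Sufficiency.** If the blocks have sections tangent to $\mathfrak s^i$, then $(\mathfrak a_\Phi\ominus V)\oplus\bigoplus\mathfrak s^i$ satisfies (F3) for the extension (1). It remains to check the blocks. Types (T) and (R) are polar by definition, and types (E) and (G) have cohomogeneity one.

Hermann actions are hyperpolar. For simple $\mathfrak g$, take $\theta$ commuting with $\sigma$ and apply (F3) to a maximal abelian subspace of $\nu$. For the diagonal in a sum of two isomorphic simple ideals, we have $\nu=\{(X,-cX)\}$ for some $c>0$, and letting $X$ range over a maximal abelian subspace gives a section. The general case is a product of these.

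For (P), put $\mathfrak s=(\mathfrak a\ominus\mathfrak b)\oplus\bar S$. Let $x,y\in S$ be orthogonal. Then $[\bar x,\bar y]=-2[\theta x,y]$ lies in the centralizer of $\mathfrak a$ in $\mathfrak k$, and
$$[[\theta x,y],x]=[[\theta x,x],y]=|\alpha|^2|x|^2y. \tag{14}$$
By polarization and the Jacobi identity, $\bar S$ is a Lie triple system. For arbitrary $x,y\in S$ we have $[Z,\bar x]=x+\theta x$, $[Z,[Z,\bar x]]=\bar x$ and $[[Z,\bar x],\bar y]\in\mathfrak a$. So $\mathfrak s$ is a Lie triple system. Finally $x+\theta x\perp\mathfrak h$, and $[\bar S,\bar S]\perp\mathfrak h$ because $S$ is a section for $K'$. Thus (F3) applies. ∎

## 7. The data of type (P)

The orbits of a block of type (P) depend only on $\mathfrak b$, on $\mathfrak v$, and on the partition of $\mathfrak v$ into $K'$-orbits. For $\mathbb RH^n$ every polar representation is allowed. For $\mathbb CH^n$ see [DDK].

For $\mathbb OH^2$ we have $\dim\mathfrak g_\alpha=8$ and $\dim\mathfrak g_{2\alpha}=7$. By (4), abelian subspaces of $\mathfrak g_\alpha$ have dimension at most one. So the condition is that $K'$ acts on $\mathfrak v$ with cohomogeneity at most one. By [BB], such a group exists exactly when $\dim\mathfrak v\ne5$.

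For $\mathbb HH^{m+1}$ we have $\mathfrak g_\alpha=\mathbb H^m$, on which $Z_K(\mathfrak a)$ acts as $Sp(m)Sp(1)$. Let $\mathfrak J\cong\operatorname{Im}\mathbb H$ be the quaternionic structure. A subspace $S$ is abelian exactly when $\mathfrak JS\perp S$. For a real subspace $W$ define
$$P_W:\mathfrak J\to\mathfrak{so}(W),\qquad P_W(J)=\operatorname{pr}_W\circ J|_W .$$
This map encodes the quaternionic Gram matrix of a real orthonormal basis of $W$. So it determines $W$ up to $Sp(m)$. A given linear map occurs exactly when that matrix is positive semidefinite of rank at most $m$.

An *atom* is a subspace $W$ together with a group $L\subset SO(W)$, of one of two kinds.

- (a) $L=SO(W)$, and either $W$ is a line or a connected subgroup of $Sp(m)Sp(1)$ is transitive on its unit sphere. These subspaces are listed in [DDR, Theorem A].
- (b) $L$ is the connected linear isotropy group of an irreducible symmetric space of rank at least two. The map $P_W$ is zero, or maps onto the centre of $\operatorname{Lie}L$, or is a multiple of a Lie algebra isomorphism onto an ideal $\mathfrak{su}(2)$ of $\operatorname{Lie}L$.

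For an atom put
$$N_W=\{(k,q)\in L\times SO(\mathfrak J):kP_W(J)k^{-1}=P_W(qJ)\text{ for all }J\}.$$
Its identity component has the same orbits as $L$; in case (b) it projects onto $L$. Let $\mathfrak r_W\subset\mathfrak{so}(\mathfrak J)$ be the projection of its Lie algebra, and $\mathfrak r'_W$ the projection of a principal isotropy algebra. Call the atom *twisted* if $\mathfrak r'_W\ne\mathfrak r_W$.

**Proposition 7.1.** *On $\mathbb HH^{m+1}$, the data of type* (P) *are exactly the sums of atoms $\mathfrak v=W_1\oplus\dots\oplus W_s$, partitioned into the orbits of $L_1\times\dots\times L_s$, such that:*

*(i) the quaternionic spans of the $W_i$ are pairwise orthogonal;*

*(ii) at most one atom is twisted, and if $W_i$ is twisted then $\mathfrak r_{W_i}\subset\mathfrak r_{W_j}$ for all $j$.*

*Proof.* Given data of type (P), decompose $\mathfrak v$ orthogonally into irreducible $K'$-modules $W_i$. By (F2), the orbits are products and (i) holds. A summand of cohomogeneity one is an atom of kind (a).

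For any other summand $W$, let $L$ be the largest connected subgroup of $SO(W)$ with the same orbits as $K'$. By [Da, EH], $L$ is an isotropy group as in (b). Moreover, the image of $K'$ is $L$, or arises from $L$ by omitting a central circle, or by replacing a factor $SO(7)$ or $SO(8)$ with $G_2$ or $Spin(7)$ respectively. Consequently every $K'$-invariant subspace of $\operatorname{Lie}L$ of dimension at most three is an ideal.

The sections of $W$ are abelian exactly when each $P_W(J)$ is tangent to the orbits, that is, when $P_W(\mathfrak J)\subset\operatorname{Lie}L$. This image is $K'$-invariant, so it is zero, the centre, or an ideal $\mathfrak{su}(2)$. In the last case equivariance makes $P_W$ conformal, hence a multiple of a Lie algebra isomorphism. So $W$ is an atom of kind (b).

Conversely, take atoms satisfying (i). The product partition has abelian sections. Since Gram matrices determine configurations up to $Sp(m)$, the largest candidate for $K'$ acts through the identity component of the fibre product of the $N_{W_i}$ over $SO(\mathfrak J)$.

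Modulo the directions generated by the kernel of $N_{W_i}\to SO(\mathfrak J)$, the tangent space of a principal orbit in $W_i$ is $\mathfrak r_{W_i}/\mathfrak r'_{W_i}$. So the fibre product has the product orbits exactly when
$$\bigcap_j\mathfrak r_{W_j}\longrightarrow\bigoplus_i\mathfrak r_{W_i}/\mathfrak r'_{W_i}$$
is onto. Subalgebras of $\mathfrak{so}(3)$ have dimension $0$, $1$ or $3$, so this is condition (ii). ∎

## 8. Proofs of the corollaries

**Corollaries 3 and 4.** A section of (1) is the product of a Euclidean space and sections of the blocks. The blocks (T) together contribute a boundary component, which is not flat if any such block occurs. The blocks (H), (E) and (G) have flat sections.

Sections of type (P) have constant curvature by (14). Sections of nontrivial blocks of type (R) have constant curvature by duality, since this holds for nontrivial polar actions on compact rank one spaces [PoT]. Finally, a flat section in a rank one space has dimension at most one. Both corollaries follow. ∎

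**Corollary 5.** The listed groups are polar by Theorem 1. They lie in the Iwasawa group $AN$, so they act freely.

Conversely, if (1) gives a foliation, so does each block. A canonical extension of canonical extensions is again a canonical extension, and all Iwasawa decompositions of a block are conjugate. So it suffices to show that each block has the stated form. This is clear for (T).

For (P), the slice representation is trivial. So $\mathfrak v$ is abelian and $K'$ can be omitted.

Blocks of types (H), (E) and (G) are hyperpolar. By [BDT], hyperpolar homogeneous foliations have the stated form, with $I=\Phi$, $\mathfrak b_\alpha\neq0$ and $\dim\mathfrak v_\alpha=1$.

For a nontrivial block of type (R), take $\mathfrak h$ to be $\theta$-stable and choose $\mathfrak a\subset\mathfrak h$. Put $\mathfrak u=\mathfrak h\cap(\mathfrak g_\alpha\oplus\mathfrak g_{2\alpha})$. The group of $\mathfrak a\oplus\mathfrak u$ acts freely with orbits of dimension $\dim(\mathfrak h\cap\mathfrak p)$, so it has the same orbits as $H$. Lemma 4.1 does not require saturation and applies to this group. It shows that $\mathfrak u$ is an ideal of $\mathfrak g_\alpha\oplus\mathfrak g_{2\alpha}$ and that $[\mathfrak v_1,\mathfrak v_1]\subset\mathfrak v$.

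If $\mathfrak u_1\ne0$, then $\mathfrak g_{2\alpha}\subset\mathfrak u$ by (4), and $\mathfrak v=\mathfrak v_1$ is abelian. If $\mathfrak u_1=0$, then $\mathfrak u=0$ and the section is a totally geodesic hypersurface. The space is then real hyperbolic, and again $\mathfrak v=\mathfrak g_\alpha$ is abelian. ∎
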